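\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\escpr}[1]{\langle#1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Stable solutions in $\hh^n$]{The regularity problem for stable solutions of semilinear equations in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that stable solutions of $-\Delta_{\hh}u=f(u)$ in the Heisenberg group $\hh^n$, with $f$ nonnegative, nondecreasing and convex, satisfy a universal interior H\"older estimate if and only if $n\le 4$. As a consequence, extremal solutions have no interior singularities for $n\le 4$, a range which includes homogeneous dimension ten.
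\end{abstract}

\maketitle

\section{Introduction}

Brezis \cite{Br} asked in which dimensions the extremal solution of $-\Delta u=\lambda f(u)$ is regular for every positive, nondecreasing, convex and superlinear $f$; see also \cite{BV} and the monograph \cite{Du}. This is a question about a priori estimates for stable solutions. In $\rr^m$ regularity was obtained by Crandall and Rabinowitz \cite{CR} for $f=e^u$ and $m\le 9$. For general $f$ it was obtained by Nedev \cite{Ne} when $m\le 3$, by Cabr\'e \cite{Ca} and Villegas \cite{Vi} when $m=4$, and finally by Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} when $m\le 9$. It fails for $m\ge 10$ \cite{JL}. Erneta \cite{Er} extended the interior estimate of \cite{CFRS} to uniformly elliptic operators with regular coefficients.

Stable solutions for the sub-Laplacian of the Heisenberg group have been studied by Ferrari and Valdinoci \cite{FV}, Birindelli, Ferrari and Valdinoci \cite{BFV} and Fazly \cite{Fa}, who proved geometric inequalities and rigidity results. To our knowledge, the regularity problem for general $f$ was open in every $\hh^n$. The arguments of \cite{CR} and \cite{Ne} carry over with $m$ replaced by the homogeneous dimension $Q=2n+2$, but the first covers only special nonlinearities with $n\le3$, and the second needs $Q<4$. The argument of \cite{CFRS} uses that the generator of the dilations is parallel to the gradient of the fundamental solution, which is false in $\hh^n$.

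We solve the interior problem for all $n$ in Theorem~\ref{th:main}. If $n\le 4$ and $f$ is nonnegative, nondecreasing and convex, then every smooth stable solution in the unit ball of $\hh^n$ satisfies
\begin{equation}\tag{*}\label{eq:intro}
\|u\|_{C^\alpha(B_{1/2})}\le C\,\|u\|_{L^1(B_1)},
\end{equation}
where $\alpha>0$ and $C$ do not depend on $f$. If $n\ge 5$ no such estimate holds. Thus $\hh^4$, where $Q=10$, behaves differently from $\rr^{10}$.

Our strategy has a parallel in the solution of the Bernstein problem for $(X,Y)$-Lipschitz surfaces in $\hh^1$ by Giovannardi and Ritor\'e \cite{GR}, which builds on \cite{CHMY,GaR,NS}. They show that the vertical slope $y=\escpr{N,T}/|N_h|$ of a stationary surface solves the Codazzi-like equation $y''-6y'y+4y^3=0$ along characteristic lines. This is the Jacobi equation of their second variation formula, evaluated on $y$. It is used twice: first to give $y$ more regularity than the surface has, and then, together with stability, to force $y=0$, so that the surface is vertical. For us the role of $y$ is played by the vertical derivative $Tu$, and that of the Codazzi-like equation by the linearized equation for $Tu$ and its vertical derivative,
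\[
L(Tu)=0,\qquad L(T^2u)=-f''(u)\,(Tu)^2,\qquad L=\Delta_\hh+f'(u).
\]

Section~\ref{sec:second} collects the consequences of the second variation that we need. In Section~\ref{sec:codazzi} we obtain the extra regularity: for every $n$,
\[
\|\Delta_\hh u\|_{L^2(B_1)}+\|T^2u\|_{L^2(B_1)}\le C\,\|u\|_{L^1(B_4)}.
\]
Since $T^2$ has homogeneous order four, this is a fourth order estimate with a constant independent of $f$. It rests on a pointwise potential estimate, Lemma~\ref{lm:key}.

In Section~\ref{sec:bernstein} we prove a Bernstein theorem for blow-up limits. By scaling, the integral of $(T^2u)^2$ over $B_R$ grows at most like $R^{Q-8}$, which is at most quadratic exactly when $n\le 4$. Stability then forces $T^2u$ to have a sign, and hence $Tu=0$. The limit lives on $\rr^{2n}$, with $2n\le 8$, where the test function of \cite{CFRS} is available.

Section~\ref{sec:main} contains the proof of \eqref{eq:intro} and the application to extremal solutions. These are smooth inside any bounded domain when $n\le4$. When $n=1$ they are also globally bounded, in a class of domains containing the convex and the $C^{1,1}$ ones. We do not prove boundedness up to the boundary for $n=2,3,4$. Also, in contrast with the interior estimate of \cite{CFRS}, ours uses the monotonicity and convexity assumed in the question of Brezis.

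\section{Preliminaries}

\subsection{The Heisenberg group}
Let $J$ be the standard complex structure of $\rr^{2n}$. The group $\hh^n$ is $\rr^{2n}\times\rr$ with the product $(z,t)*(z',t')=(z+z',t+t'+\tfrac12\escpr{Jz,z'})$. For $1\le i\le 2n$ we put
\[
T=\partial_t,\qquad X_i=\partial_{z_i}+\tfrac12(Jz)_i\,T,\qquad \tilde X_i=X_i-(Jz)_i\,T.
\]
The fields $X_i$ are left-invariant, the $\tilde X_i$ are right-invariant, and $T=[X_1,X_{n+1}]$. From now on $\nabla=(X_1,\dots,X_{2n})$ and $\Delta=\Delta_\hh=\sum_iX_i^2$. Both $T$ and $\tilde X_i$ commute with $\Delta$. The dilations $(z,t)\mapsto(rz,r^2t)$ are generated by $\EE=\sum_i z_iX_i+2tT$, which has divergence $Q=2n+2$ and satisfies $[X_i,\EE]=X_i$.

The gauge $|p|=(|z|^4+16t^2)^{1/4}$ defines a distance $d(p,q)=|q^{-1}*p|$. Its balls are denoted by $B_r(p)$, and $B_r=B_r(0)$. H\"older norms refer to $d$. We write $\|h\|_B$ for the $L^2$ norm of $h$ on $B$, $(h)_B$ for its mean value, and
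\[
\omega(h,B)=\big(|h-(h)_B|\big)_B
\]
for its mean oscillation. Sobolev spaces are the horizontal ones. Unless otherwise stated, constants depend only on $n$ and on their subscripts.

\subsection{Linear estimates}
We use the Sobolev and Poincar\'e inequalities and the compactness of $W^{1,2}_{\rm loc}\subset L^2_{\rm loc}$, see \cite{Fo,Je,GN}. We also use the subelliptic estimate \cite{Fo}
\begin{equation}\label{eq:sub}
\|h\|_{B_1}+\|\nabla h\|_{B_1}+\|\nabla^2h\|_{B_1}\le C\big(\|\Delta h\|_{B_2}+\|h\|_{L^1(B_2)}\big),
\end{equation}
where $\nabla^2h=(X_iX_jh)$. Observe that $|Th|\le2|\nabla^2h|$. For every $\eps>0$,
\begin{equation}\label{eq:interp}
\begin{aligned}
\|h\|_{B_1}+\|\nabla h\|_{B_1}&\le\eps\|\Delta h\|_{B_2}+C_\eps\|h\|_{L^1(B_2)},\\
\|Th\|_{B_1}&\le\eps\|T^2h\|_{B_2}+C_\eps\|h\|_{B_2}.
\end{aligned}
\end{equation}
The first inequality follows from \eqref{eq:sub} and compactness, and the second from an integration by parts in $t$.

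The two halves of the Harnack inequality hold for weak super- and subsolutions \cite{CDG}. If $h\ge0$ and $-\Delta h=\nu\ge0$ in $B_{4r}(p)$, then
\begin{equation}\label{eq:wh}
(h)_{B_r(p)}+r^{2-Q}\nu(B_r(p))\le C\inf_{B_r(p)}h.
\end{equation}
The bound for $\nu$ comes from the one for the mean on $B_{2r}(p)$ by testing with a cut-off function. If $-\Delta h\le a+bh$ in $B_r(p)$, with constants $a,b\ge0$ and $br^2\le A$, then
\begin{equation}\label{eq:lb}
\sup_{B_{r/2}(p)}h\le C_A\big((h^+)_{B_r(p)}+ar^2\big).
\end{equation}

\subsection{Potentials}
The fundamental solution of $-\Delta$ is $\Gamma(p)=c_n|p|^{2-Q}$. The potential of a compactly supported measure $\mu\ge0$ is $G\mu(p)=\int\Gamma(q^{-1}*p)\,d\mu(q)$. Considering separately $|p|\ge2r$ and $|p|<2r$, we see that $(\Gamma)_{B_r(p)}\le C\,\Gamma(p)$. Hence every potential $N=G\mu$ satisfies
\begin{equation}\label{eq:pot}
(N)_{B_r(p)}\le CN(p),\qquad G\big(1_{B_r(p)}N\big)\le Cr^2N\quad\text{in }B_r(p).
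\end{equation}
The second inequality follows from the first by summing over dyadic annuli.

\subsection{Stable solutions}
\begin{definition}
For an open set $\Om\subset\hh^n$, let $\St(\Om)$ be the set of $u\in C^\infty(\Om)$ with the following two properties.
\begin{enumerate}
\item $-\Delta u=f(u)$ for some smooth $f$, defined on an interval containing $u(\Om)$, with $f,f',f''\ge0$.
\item $u$ is \emph{stable}: $\II(\varphi,\varphi)\ge0$ for every Lipschitz $\varphi$ with compact support in $\Om$, where
\[
\II(\varphi,\psi)=\int\escpr{\nabla\varphi,\nabla\psi}-f'(u)\,\varphi\psi.
\]
\end{enumerate}
\end{definition}

Since $f$ is not fixed, this class is preserved by left translations, by dilations, and by the maps $u\mapsto au+b$ with $a>0$. Throughout the paper we write
\[
F=f(u),\qquad V=f'(u),\qquad L=\Delta+V.
\]
A \emph{subsolution} is a locally Lipschitz function $h$ with $Lh\ge0$ in the sense of distributions.

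\section{The second variation formula}\label{sec:second}

We first write $\II$ in terms of a positive Jacobi function, as in \cite{FCS}.

\begin{lemma}\label{lm:jacobi}
Let $u\in\St(\Om)$ and let $B\Subset\Om$ be a ball. There is a smooth $\phi>0$ on $B$ with $L\phi=0$. Put
\[
Dh=\phi\,\nabla(h/\phi)=\nabla h-h\,\nabla\log\phi.
\]
If $h$ and $\varphi$ are locally Lipschitz in $B$ and $\varphi$ has compact support, then
\begin{equation}\label{eq:ground}
\II(h,\varphi)=\int\escpr{Dh,D\varphi},\qquad \|D\varphi\|_B\le\|\nabla\varphi\|_B.
\end{equation}
If $Lh=0$, or if $h$ is a nonnegative subsolution, then for every cut-off function $\eta$
\begin{equation}\label{eq:cacc}
\|\eta\,Dh\|_B\le2\,\|h\nabla\eta\|_B.
\end{equation}
\end{lemma}

\begin{proof}
The first Dirichlet eigenvalue of $-L$ in $B$ is positive. Otherwise a nonnegative eigenfunction, extended by zero, would minimize $\II$ in a larger ball. It would be superharmonic there, contradicting \eqref{eq:wh}. So we can solve $-L\psi=V$ in $W^{1,2}_0(B)$, and testing with $\psi^-$ gives $\psi\ge0$. We take $\phi=1+\psi$, which is smooth by hypoellipticity.

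The identity in \eqref{eq:ground} is an integration by parts, and the inequality follows from $V\ge0$. Finally,
\[
0\ge\II(h,\eta^2h)=\int\eta^2|Dh|^2+2\eta h\escpr{\nabla\eta,Dh}
\]
implies \eqref{eq:cacc}.
\end{proof}

Differentiating the equation along right-invariant fields, as in \cite{BFV}, and using the chain rule, we get
\begin{equation}\label{eq:codazzi}
L(Tu)=L(\tilde X_iu)=0,\qquad L(T^2u)=-f''(u)(Tu)^2,\qquad LF=f''(u)|\nabla u|^2.
\end{equation}
By convexity and Kato's inequality, the functions $F$, $|Tu|$ and
\[
w=\max\{-T^2u,0\}
\]
are nonnegative subsolutions.

\begin{lemma}\label{lm:F}
If $u\in\St(B_3)$, then $\|F\|_{B_1}^2\le C\,\|F\|_{B_2}\big(\|\nabla u\|_{B_2}+\|Tu\|_{B_2}\big)$.
\end{lemma}

\begin{proof}
Let $D_i$ be the components of $D$. The terms containing $\phi$ cancel in
\[
\sum_i\big(X_iu\,D_iF-F\,D_i(X_iu)\big)=\escpr{\nabla u,\nabla F}-F\Delta u=V|\nabla u|^2+F^2.
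\]
By \eqref{eq:cacc}, $\|DF\|_{B_1}\le C\|F\|_{B_2}$. Moreover
\[
D(X_iu)=D(\tilde X_iu)+(Jz)_i\,D(Tu)+Tu\,\nabla(Jz)_i,
\]
so \eqref{eq:cacc} and \eqref{eq:codazzi} give $\|D(X_iu)\|_{B_1}\le C(\|\nabla u\|_{B_2}+\|Tu\|_{B_2})$. We conclude by integrating the first identity over $B_1$.
\end{proof}

The next inequality is the Heisenberg version of one in \cite{CFRS}. We shall use it only after the vertical variable has been eliminated.

\begin{lemma}\label{lm:dil}
If $u\in\St(\Om)$ and $\eta$ is Lipschitz with compact support in $\Om$, then
\begin{equation}\label{eq:dil}
\int\big((Q-2)\eta^2+\EE\eta^2\big)|\nabla u|^2-2\,\EE u\,\escpr{\nabla u,\nabla\eta^2}-(\EE u)^2|\nabla\eta|^2\le0.
\end{equation}
\end{lemma}

\begin{proof}
We have $L(\EE u)=2\Delta u$. Hence $\II(\eta\,\EE u,\eta\,\EE u)\ge0$ reads
\[
2\int\eta^2\,\EE u\,\Delta u\le\int(\EE u)^2|\nabla\eta|^2.
\]
Now integrate by parts on the left, using $2\escpr{\nabla\EE u,\nabla u}=\EE|\nabla u|^2+2|\nabla u|^2$.
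\end{proof}

\section{A Codazzi-like estimate for the vertical derivative}\label{sec:codazzi}

In this section $n$ is arbitrary. Since $\Delta Tu=-V\,Tu$, to estimate $T^2u$ it suffices to estimate $V\,Tu$. For $u\in\St(B_5)$ let $[a,b]=u(\overline B_4)$, and consider the function used by Nedev \cite{Ne},
\[
g=\int_a^uf'(s)^2\,ds.
\]
It satisfies $V^2(Tu)^2=Tu\,Tg$. We first bound $g$ by the potential of $LF$.

\begin{lemma}\label{lm:key}
Let $u\in\St(B_5)$. Fix $\chi\in C_0^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$, and let $N=G(\chi\,LF)$. Then
\begin{equation}\label{eq:key}
g\le C\,(F+VN)\quad\text{in }B_1,\qquad\text{and}\qquad\|N\|_{B_2}\le C\,\|F\|_{B_4}.
\end{equation}
\end{lemma}

\begin{proof}
Stability, tested with a cut-off function, gives a constant $C_0$ with
\begin{equation}\label{eq:morrey}
(V)_{B_r(p)}\le C_0\,r^{-2}\qquad\text{for }p\in B_1,\ r\le1.
\end{equation}
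In particular $f'(a)\le C_0$. For $\ell\ge\ell_0:=32C_0$ we define, in $B_4$,
\[
s_\ell=\max\{s\in[a,b]:f'(s)\le\ell\},\qquad E_\ell=\{u>s_\ell\}=\{V>\ell\},
\]
\[
U_\ell=(u-s_\ell)^+=\int_a^u1_{\{f'(s)>\ell\}}\,ds,\qquad\mu_\ell=\Delta U_\ell+F1_{E_\ell},\qquad N_\ell=G(\chi\mu_\ell).
\]
By Kato's inequality $\mu_\ell$ is a nonnegative measure. The difference $\chi\mu_\ell-\Delta(\chi U_\ell)$ is a bounded function, so $N_\ell$ is continuous and belongs to $W^{1,2}_{\rm loc}$. Moreover
\[
\int_{\ell_0}^\infty\mu_\ell\,d\ell=\operatorname{div}\big((V-\ell_0)^+\nabla u\big)+(V-\ell_0)^+F=1_{E_{\ell_0}}f''(u)|\nabla u|^2,
\]
and therefore
\begin{equation}\label{eq:sum}
\int_{\ell_0}^\infty N_\ell\,d\ell\le N.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
U_\ell-U_{2\ell}\le C\,(N_\ell+N_{2\ell})\qquad\text{in }B_1.
\end{equation}

The left-hand side vanishes outside $E_\ell$, so let $p\in E_\ell\cap B_1$. The ratio $|E_\ell\cap B_r(p)|/|B_r|$ is continuous in $r$, equals $1$ for small $r$, and is at most $C_0/(\ell r^2)$ by \eqref{eq:morrey}. Hence there is a ball $B=B_\rho(p)$ with
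\[
|E_\ell\cap B|=\tfrac12|B|,\qquad\ell\rho^2\le2C_0.
\]
In particular $\rho\le1/4$. The function $P=U_\ell+N_\ell$ is nonnegative and solves $-\Delta P=F1_{E_\ell}$ in $B_2$. On one half of $B$ we have $F1_{E_\ell}\ge f(s_\ell)$, and on the other half $P=N_\ell$. So \eqref{eq:wh} and \eqref{eq:pot} give
\begin{equation}\label{eq:mean}
(U_\ell)_B+\rho^2f(s_\ell)\le C\inf_BP\le C\,(N_\ell)_B\le C\,N_\ell(p).
\end{equation}

Next we pass from the mean value to the value at $p$. Let $h=U_\ell-U_{2\ell}\ge0$. On $E_\ell\setminus E_{2\ell}$ we have $F\le f(s_\ell)+2\ell h$. Hence
\[
-\Delta h=F1_{E_\ell\setminus E_{2\ell}}+\mu_{2\ell}-\mu_\ell\le f(s_\ell)+2\ell h+\mu_{2\ell}.
\]
Let $B'=B_{\theta\rho}(p)$ and $S=N_{2\ell}+4\ell\,G(1_{B'}N_{2\ell})$. By \eqref{eq:pot} and $\ell\rho^2\le2C_0$, we can fix $\theta=\theta(n)\in(0,1)$ so that $0\le S\le2N_{2\ell}$ in $B'$. In $B'$ we then have $-\Delta S=\mu_{2\ell}+4\ell N_{2\ell}\ge\mu_{2\ell}+2\ell S$, and so
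\[
-\Delta(h-S)\le f(s_\ell)+2\ell\,(h-S).
\]
Since $(h-S)^+\le U_\ell$, inequalities \eqref{eq:lb} and \eqref{eq:mean} yield $h(p)-S(p)\le CN_\ell(p)$. This proves \eqref{eq:claim}.

If $f'(s)\ge2\ell_0$, the integral of $\ell$ over $\{\ell\ge\ell_0:\ell<f'(s)\le2\ell\}$ equals $\frac38f'(s)^2$. If $f'(s)<2\ell_0$, then $f'(s)^2\le2\ell_0f'(s)$. Integrating in $s\in[a,u]$ we obtain
\[
g\le2\ell_0F+\frac83\int_{\ell_0}^\infty\ell\,(U_\ell-U_{2\ell})\,d\ell.
\]
The integrand vanishes unless $\ell<V$. So \eqref{eq:claim} and \eqref{eq:sum} imply the first inequality in \eqref{eq:key}.

For the second one, note that $N$ is smooth, and that $N=O(|p|^{2-Q})$ and $\nabla N=O(|p|^{1-Q})$ at infinity. By \eqref{eq:ground}, \eqref{eq:cacc} and the Sobolev inequality,
\begin{align*}
\|\nabla N\|_{\hh^n}^2=\int\chi N\,LF&=-\int\escpr{DF,D(\chi N)}\\
&\le\|DF\|_{B_3}\|\nabla(\chi N)\|_{B_3}\le C\,\|F\|_{B_4}\|\nabla N\|_{\hh^n}.
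\end{align*}
One more application of the Sobolev inequality ends the proof.
\end{proof}

\begin{proposition}\label{pr:TT}
If $u\in\St(B_5)$, then
\[
\|T^2u\|_{B_{1/4}}^2\le C\,\|F\|_{B_4}\big(\|T^2u\|_{B_2}+\|Tu\|_{B_2}\big)+C\,\|Tu\|_{B_2}^2.
\]
\end{proposition}

\begin{proof}
Take $\eta\in C^\infty_0(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. Let $h=w+|Tu|$, a nonnegative subsolution. Since $g\ge0$, an integration by parts and Lemma~\ref{lm:key} give
\[
\int\eta^2V^2(Tu)^2=-\int g\,\big(\eta^2\,T^2u+Tu\,T\eta^2\big)\le C\int g\,\eta h\le C\int(F+VN)\,\eta h.
\]
The function $H=F+N$ satisfies $LH=VN$ in $B_2$. Thus it is a nonnegative subsolution there, and $\|H\|_{B_2}\le C\|F\|_{B_4}$. Applying \eqref{eq:cacc} to both $H$ and $h$,
\[
\int VN\,\eta h=-\int\escpr{DH,D(\eta h)}\le C\,\|F\|_{B_4}\|h\|_{B_2}.
\]
Therefore $\|\Delta Tu\|_{B_{1/2}}^2\le C\|F\|_{B_4}\|h\|_{B_2}$. It remains to apply \eqref{eq:sub} to $Tu$.
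\end{proof}

\begin{theorem}\label{th:apriori}
For every $n\ge1$ and $u\in\St(B_4)$,
\[
\|\nabla u\|_{B_1}+\|\nabla^2u\|_{B_1}+\|T^2u\|_{B_1}\le C\,\|u\|_{L^1(B_4)}.
\]
\end{theorem}

\begin{proof}
Suppose first that $u\in\St(B_{64})$, and put
\[
A(r)=\|F\|_{B_r}+\|T^2u\|_{B_r},\qquad\beta=\|\nabla u\|_{B_8}+\|Tu\|_{B_8}.
\]
By Proposition~\ref{pr:TT}, Lemma~\ref{lm:F} and \eqref{eq:interp}, for all $\eps_1,\eps_2,\eps_3>0$,
\begin{align*}
A(1/4)&\le\eps_1A(32)+C_{\eps_1}\big(\|F\|_{B_4}+\beta\big),\\
\|F\|_{B_4}&\le\eps_2A(32)+C_{\eps_2}\,\beta,\\
\beta&\le\eps_3A(32)+C_{\eps_3}\|u\|_{L^1(B_{32})}.
\end{align*}
Choosing the three parameters in this order, we get for every $\eps>0$
\begin{equation}\label{eq:eps}
A(1/4)\le\eps A(32)+C_\eps\|u\|_{L^1(B_{32})}.
\end{equation}

We remove the first term on the right by the covering argument of Simon \cite{Si}. Let $u\in\St(B_4)$ and $R<4$. Set
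\[
\sigma(q,r)=r^{Q/2+2}\|F\|_{B_r(q)}+r^{Q/2+4}\|T^2u\|_{B_r(q)},
\]
and let $\Sigma<\infty$ be the supremum of $\sigma(q,r/2)$ over all balls $B_r(q)\subset B_R$. For such a ball, the rescaled form of \eqref{eq:eps} gives $\sigma(q,r/256)\le\eps\Sigma+C_\eps\|u\|_{L^1(B_4)}$ for every $\eps>0$. We can cover $B_{r/2}(q)$ by a bounded number of balls $B_{r/512}(q_i)$ with $B_{r/2}(q_i)\subset B_r(q)$. Hence $\Sigma\le C\eps\Sigma+C_\eps\|u\|_{L^1(B_4)}$. Taking $\eps$ small and letting $R\to4$, we get $A(2)\le C\|u\|_{L^1(B_4)}$. We conclude by \eqref{eq:sub}.
\end{proof}

\section{A Bernstein theorem for limits of stable solutions}\label{sec:bernstein}

\begin{theorem}\label{th:bernstein}
Let $n\le4$. Let $u_k\in\St(B_{4k})$, $k\ge2$, satisfy
\begin{equation}\label{eq:bmo}
\omega(u_k,B_r(q))\le2\qquad\text{whenever }2\le r\le k\text{ and }|q|\le k.
\end{equation}
Then $\omega(u_k,B_1)\to0$.
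\end{theorem}

\begin{proof}
We may assume $(u_k)_{B_2}=0$. Theorem~\ref{th:apriori}, rescaled and applied to $u_k-(u_k)_{B_{4R}}$, gives
\begin{equation}\label{eq:growth}
\int_{B_R}R^2|\nabla u_k|^2+R^4|\nabla^2u_k|^2+R^8(T^2u_k)^2\le CR^Q,\qquad1\le R\le k/4.
\end{equation}
Thus every subsequence has a further subsequence along which $u_k\to u$ in $W^{1,2}_{\rm loc}(\hh^n)$. The limit is superharmonic and satisfies \eqref{eq:bmo} and \eqref{eq:growth} with $k=\infty$. We must show that it is constant.

\smallskip
\emph{Step 1: $T^2u$ has a sign.} Let $w_k=\max\{-T^2u_k,0\}$. Let $\phi_k$ be the function given by Lemma~\ref{lm:jacobi} on $B_{2k}$, normalized by $\inf_{B_1}\phi_k=1$. It is superharmonic, so \eqref{eq:wh} gives, for $1\le R\le k/4$,
\begin{equation}\label{eq:phi}
(\phi_k)_{B_R}\le C,\qquad\inf_{B_R}\phi_k\ge C^{-1}R^{-Q}.
\end{equation}
We treat the quotient $w_k/\phi_k$ in the spirit of the Liouville theorem of \cite{BCN}. Let $\eta_k$ be a logarithmic cut-off function, equal to $1$ on $B_{\sqrt k}$ and to $0$ outside $B_{k/4}$, with $|\nabla\eta_k|\le C/(|p|\log k)$. As $Q\le10$, \eqref{eq:growth} gives $\int_{B_R}w_k^2\le CR^2$. Summing over dyadic annuli in \eqref{eq:cacc}, we get
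\[
\int_{B_{\sqrt k}}\phi_k^2\,|\nabla(w_k/\phi_k)|^2\le4\int w_k^2|\nabla\eta_k|^2\le\frac C{\log k}.
\]
By \eqref{eq:phi}, $\nabla(w_k/\phi_k)\to0$ in $L^2_{\rm loc}$. There are two cases.

Suppose $|\{w_k=0\}\cap B_R|\to0$ for every $R$. The function $(T^2u_k)^+$ vanishes outside $\{w_k=0\}$ and is bounded in $L^2_{\rm loc}$. So it tends to $0$ in $L^1_{\rm loc}$, and $T^2u\le0$.

Otherwise, along a subsequence, $|\{w_k=0\}\cap B_{R_0}|$ is bounded away from zero for some $R_0$. The Poincar\'e inequality then gives $w_k/\phi_k\to0$ in $L^2_{\rm loc}$. Since $\phi_k$ is bounded in $L^1_{\rm loc}$, $w_k\to0$ locally in measure. As $w_k$ is bounded in $L^2_{\rm loc}$, it tends to $0$ in $L^1_{\rm loc}$, and $T^2u\ge0$.

\smallskip
\emph{Step 2: $u$ is vertical.} Comparing mean values on a chain of dyadic balls, we deduce from \eqref{eq:bmo} that $\int_{B_R(q)}|u|\le C_R\log(2+|q|)$. Given $0\le\xi\in C_0^\infty(\rr^{2n})$, the function $h(t)=\int\xi(z)u(z,t)\,dz$ is convex or concave by Step 1, and $\int_t^{t+1}|h|=O(\log|t|)$ as $|t|\to\infty$. So $h$ is constant. Hence $Tu=0$. Moreover, for $\eta\in C_0^\infty(\hh^n)$,
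\[
\int\eta\,(Tu_k)^2=-\int(u_k-u)\,T(\eta\,Tu_k)\longrightarrow0
\]
by \eqref{eq:growth}. Therefore $\EE u_k\to\EE u$ in $L^2_{\rm loc}$, and $u$ satisfies \eqref{eq:dil}.

\smallskip
\emph{Step 3: $u$ is constant.} Here we follow \cite{CFRS}. We regard $u$ as a superharmonic function on $\rr^m$, with $m=2n\le8$. On the Euclidean balls $\dd_R$, \eqref{eq:growth} gives
\begin{equation}\label{eq:egrowth}
\int_{\dd_R}R^2|\nabla u|^2+R^4|\nabla^2u|^2\le CR^m,\qquad R\ge1.
\end{equation}
If $m=2$, letting $R\to\infty$ shows that $u$ is affine with finite energy, hence constant. Assume $m\ge4$.

In \eqref{eq:dil} take $\eta=\zeta(z)\,\psi(t/\tau)$, where $\psi\in C_0^\infty(\rr)$ and $\int\psi^2=1$. Divide by $\tau$ and let $\tau\to\infty$. Since $\int2t\,(\psi^2)'\,dt=-2$ and $Q-4=m-2$, we obtain
\[
\int_{\rr^m}\big((m-2)\zeta^2+\escpr{z,\nabla\zeta^2}\big)|\nabla u|^2-2\escpr{z,\nabla u}\escpr{\nabla u,\nabla\zeta^2}-\escpr{z,\nabla u}^2|\nabla\zeta|^2\le0.
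\]
Choose $\zeta=\max\{|z|,\eps\}^{(2-m)/2}\,\xi_R$, where $\xi_R$ is a standard cut-off function for $\dd_R\subset\dd_{2R}$. The integrand is nonnegative on $\dd_\eps$. Letting $\eps\to0$, and writing $\partial_r$ for the radial derivative, we get
\begin{equation}\label{eq:radial}
\frac{(m-2)(10-m)}4\int_{\dd_R}|z|^{2-m}(\partial_ru)^2\le CR^{2-m}\int_{\dd_{2R}}|\nabla u|^2.
\end{equation}
By \eqref{eq:egrowth}, $|z|^{2-m}(\partial_ru)^2$ is integrable on $\rr^m$.

Again by \eqref{eq:egrowth}, the functions $u(Rz)-(u)_{\dd_R}$ converge in $W^{1,2}_{\rm loc}(\rr^m)$ along a sequence $R\to\infty$. The limit is superharmonic, and its radial derivative vanishes by the integrability just proved. Such a function has constant spherical means. So it is harmonic and, being homogeneous of degree zero, constant. Thus the right-hand side of \eqref{eq:radial} tends to zero along the sequence. It follows that $\partial_ru=0$, and $u$ is constant for the same reason.
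\end{proof}

\section{The regularity problem for stable solutions}\label{sec:main}

\begin{theorem}[Interior regularity]\label{th:main}
If $n\le4$, there are $\alpha\in(0,1)$ and $C$, depending only on $n$, such that
\[
\|u\|_{C^\alpha(B_{1/2})}\le C\,\|u\|_{L^1(B_1)}\qquad\text{for all }u\in\St(B_1).
\]
If $n\ge5$, there is a sequence in $\St(B_1)$ which is bounded in $L^1(B_1)$ and unbounded at the origin.
\end{theorem}

\begin{proof}
Let $n\le4$. There is $K\ge4$ such that every $u\in\St(B_{4K})$ satisfies
\begin{equation}\label{eq:decay}
\omega(u,B_r(q))\ge2\,\omega(u,B_1)\qquad\text{for some }r\in[2,K],\ |q|\le K.
\end{equation}
Indeed, counterexamples $u_k$ for $K=k$, normalized by $\omega(u_k,B_1)=1$, would contradict Theorem~\ref{th:bernstein}.

Let $u\in\St(B_1)$, $q_0\in B_{3/4}$ and $r_0\le\delta:=1/(32K)$. As long as $r_j\le\delta$, we apply \eqref{eq:decay}, rescaled to $B_{r_j}(q_j)$. It provides $r_{j+1}\in[2r_j,Kr_j]$ and $q_{j+1}$ with $d(q_j,q_{j+1})\le Kr_j$ such that
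\[
\omega(u,B_{r_{j+1}}(q_{j+1}))\ge2\,\omega(u,B_{r_j}(q_j)).
\]
The centers move by at most $2K\delta=1/16$ in total, so all the balls involved lie in $B_1$. The process stops at an index $j$ with $\delta<r_j\le K^jr_0$. With $\alpha=\log2/\log K$ we get
\[
\omega(u,B_{r_0}(q_0))\le2^{-j}\,\omega(u,B_{r_j}(q_j))\le C\,r_0^\alpha\,\|u\|_{L^1(B_1)}.
\]
Summing over dyadic radii gives $|u(q_0)-(u)_{B_r(q_0)}|\le Cr^\alpha\|u\|_{L^1(B_1)}$ for $r\le\delta$. These two bounds imply the H\"older estimate.

Now let $m=2n\ge10$. For $0<\lambda<2(m-2)$, the minimal solutions $u_\lambda$ of $-\Delta u=\lambda e^u$ in $\dd_1\subset\rr^m$ with zero boundary values are smooth. They increase strictly to $-2\log|z|$ as $\lambda\uparrow2(m-2)$, see \cite{JL,BV}. Regarded as functions independent of $t$, they solve the same equation in $B_1\subset\hh^n$. For $\lambda'>\lambda$, the positive function $\psi=u_{\lambda'}-u_\lambda$ satisfies $-\Delta\psi\ge\lambda e^{u_\lambda}\psi$. Multiplying by $\varphi^2/\psi$ and integrating over $B_1$ shows that $u_\lambda\in\St(B_1)$. These functions are bounded in $L^1(B_1)$, and $u_\lambda(0)\to\infty$.
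\end{proof}

\begin{remark}
If $n\le4$, every $u\in\St(\hh^n)$ which is bounded below is constant. Indeed, we may assume $u\ge0$, and then $(u)_{B_R}\le Cu(0)$ by \eqref{eq:wh}. So the H\"older seminorm of $u$ in $B_{R/2}$ is at most $CR^{-\alpha}u(0)$. The Euclidean counterpart is due to Dupaigne and Farina \cite{DF}.
\end{remark}

We end with the question of Brezis. Let $\Om\subset\hh^n$ be a bounded domain. Let $f:[0,\infty)\to(0,\infty)$ be smooth, nondecreasing and convex, with $f(s)/s\to\infty$ as $s\to\infty$. Consider
\[
-\Delta u=\lambda f(u)\quad\text{in }\Om,\qquad0\le u\in W^{1,2}_0(\Om)\cap L^\infty(\Om).
\]
The usual construction by monotone iteration \cite{Du} uses only the maximum principle and the first Dirichlet eigenfunction, and applies without change. It gives $\lambda^*\in(0,\infty)$ such that there is no solution for $\lambda>\lambda^*$, and a minimal solution $u_\lambda\in C^\infty(\Om)$, strictly increasing in $\lambda$, for $0<\lambda<\lambda^*$. The \emph{extremal solution} is $u^*=\lim_{\lambda\uparrow\lambda^*}u_\lambda$.

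\begin{theorem}\label{th:extremal}
If $n\le4$, then $u^*\in C^\infty(\Om)$. If $n=1$ and there is $c>0$ such that
\begin{equation}\label{eq:density}
|B_r(q)\setminus\Om|\ge c\,|B_r|\qquad\text{for all }q\in\partial\Om,\ r>0,
\end{equation}
then also $u^*\in L^\infty(\Om)$.
\end{theorem}

Condition \eqref{eq:density} allows characteristic points. It holds for Euclidean convex domains, because left translations are affine and $B_r=-B_r$. It also holds for $C^{1,1}$ domains \cite{MM}.

\begin{proof}
Let $u=u_\lambda$ with $\lambda^*/2<\lambda<\lambda^*$. Constants may now depend on $f$ and $\Om$, but not on $\lambda$. By convexity, $u_{\lambda'}-u$ is a positive supersolution of the linearized equation for $\lambda'\in(\lambda,\lambda^*)$. So $u\in\St(\Om)$, as in the previous proof. If $(\lambda_1,\varphi_1)$ is the first Dirichlet eigenpair, then $\lambda\int f(u)\varphi_1=\lambda_1\int u\varphi_1$. By superlinearity $\int u\varphi_1\le C$. Theorem~\ref{th:main} shows that $u^*$ is a locally H\"older continuous solution. It is smooth by subelliptic regularity \cite{Fo}.

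Let now $n=1$ and $M=\sup u$. We first recall the estimate of Nedev \cite{Ne}. Put $\tilde f=f-f(0)$ and $\gamma(s)=\int_0^sf'^2$, so that $\gamma\le\tilde ff'$. Testing stability with $\tilde f(u)$ and the equation with $\gamma(u)$ gives
\[
\int_\Om\tilde f(u)\big(\tilde ff'-\gamma\big)(u)\le f(0)\int_\Om\gamma(u)\le f(0)\int_\Om\tilde f(u)f'(u).
\]
Fix $s_0$ with $\tilde f(s_0)=4f(0)$. Since $f'\to\infty$, for large $s$ we have
\[
(\tilde ff'-\gamma)(s)\ge\tilde f(s_0)\big(f'(s)-f'(s_0)\big)\ge2f(0)f'(s).
\]
Hence $\int_\Om\tilde f(u)f'(u)\le C$. As $\tilde f(u)\le Mf'(u)$, the function $F=\lambda f(u)1_\Om$ satisfies
\begin{equation}\label{eq:nedev}
\|F\|_{\Om}^2\le C\,(1+M).
\end{equation}

Extend $u$ by zero, so that $-\Delta u\le F$ in $\hh^1$. Fix $q\in\partial\Om$, and put $a(r)=(u)_{B_r(q)}$ and $P=G(1_{B_r(q)}F)$. The function $h=(u-P)^+$ is subharmonic in $B_r(q)$ and vanishes outside $\Om$. By \eqref{eq:density} and \eqref{eq:wh}, applied to $\sup_{B_{4s}(q)}h-h$, the supremum of $h$ decreases by a fixed factor from $B_{4s}(q)$ to $B_s(q)$. Together with \eqref{eq:lb}, this gives $\sup_{B_{\theta r}(q)}h\le\frac12a(r)$ for a fixed small $\theta$. Since $Q=4$,
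\[
(P)_{B_{\theta r}(q)}\le Cr^{-2}\int_{B_r(q)}F\le C\,\|F\|_\Om.
\]
Thus $a(\theta r)\le\frac12a(r)+C\|F\|_\Om$. Starting from $\|u\|_\Om\le C\|F\|_\Om$ and iterating, we find $a(r)\le C\|F\|_\Om$ for all $r>0$.

Finally let $p\in\Om$, and let $q\in\partial\Om$ be a nearest point, at distance $r$. Theorem~\ref{th:main} gives
\[
u(p)\le C\,(u)_{B_r(p)}\le C\,a(2r)\le C\,\|F\|_\Om.
\]
By \eqref{eq:nedev}, $M^2\le C(1+M)$. So $M$ is bounded independently of $\lambda$.
\end{proof}

\end{document}
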